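\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\title[Blow-up for the non-elliptic NLS]{Solutions to the non-elliptic NLS that blow up on a prescribed set}
\author{Claude}
\date{Autonomous unpublished manuscript}

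\begin{document}

\begin{abstract}
We construct finite energy solutions of the non-elliptic (hyperbolic) NLS equation $i\partial_t\psi+\cD\psi+|\psi|^{p-1}\psi=0$ on $\R^d$ that blow up in finite time. Let $d_+\ge1$ be the number of positive directions of the second order operator $\cD$. The construction applies to the cubic equation, with $H^\infty$ data, whenever $d_+\ge3$, and to every signature when $p$ is slightly above $1+4/d_+$. To our knowledge, no such solution was known for any power in any dimension. The solutions concentrate along a submanifold, with a lower-dimensional self-similar cross-section, and their blow-up set is an arbitrary nonempty compact subset of that submanifold. For the usual focusing NLS this gives blow-up on hypersurfaces and knots that have no symmetry. The cubic equation with $d_+\le2$ is not covered.
\end{abstract}

\maketitle

\section{Introduction}

We study the NLS equation on $\R^d$, $d\ge2$, with dispersion of arbitrary signature:
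\begin{equation}\label{E:NLS}
i\partial_t\psi+\cD\psi+|\psi|^{p-1}\psi=0,\qquad
\cD=\sum_{j\le d_+}\partial_{X_j}^2-\sum_{j>d_+}\partial_{X_j}^2 ,
\end{equation}
where $\psi=\psi(t,X)\in\C$, $p>1$ and $1\le d_+\le d$. For $d_+=d$ this is the focusing NLS. For $d_+<d$ it is the \emph{non-elliptic} NLS, which models wave packets on deep water and optical pulses in normally dispersive media. If $\sigma>d/2$ is an integer, and $p$ is odd or $p>\sigma+1$, the Cauchy problem is locally well-posed in $H^\sigma$, and a solution continues as long as it stays bounded. For every $p$, bounded solutions of finite mass are unique.

Put $[X,X']=\sum_{j\le d_+}X_jX_j'-\sum_{j>d_+}X_jX_j'$. The flow conserves the mass and the energy
$$
M(\psi)=\int|\psi|^2\,dX,\qquad
E(\psi)=\int\Big([\nabla\psi,\nabla\bar\psi]-\frac{2}{p+1}|\psi|^{p+1}\Big)dX .
$$

When $d_+=d$ and $p\ge1+4/d$, the virial identity yields many blow-up solutions; see \cite{SS}, and \cite{Yang} for the recent removal of the variance and symmetry hypotheses in the 3d cubic case. When $d_+<d$, the weight in the corresponding identity is $[X,X]$, which has no sign, and the argument fails. There are also no localized standing waves to perturb \cite{GS2}. To our knowledge, it has been open since the work of Ghidaglia--Saut \cite{GS1} whether any regular finite energy solution of a non-elliptic NLS blows up in finite time; see \cite[Chapter 9]{SS} and the survey \cite{SW}. The singular solutions we know of are of other kinds. Those invariant under translations or hyperbolic rotations (cf.\ \cite{KNZ}) have infinite mass. In the dispersive blow-up of \cite{BPSS}, a rough solution becomes unbounded while its Sobolev norm stays finite.

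Our starting point is the construction of blow-up on a contracting sphere by Holmer--Perelman--Roudenko \cite{HPR}; see also Merle--Rapha\"el--Szeftel \cite{MRS}. There, a one-dimensional soliton is placed across a sphere, and the effect of the other directions is removed to a high order $N$. An exact solution is then recovered from the singular time by an estimate that loses a factor $C/t$, which is harmless once $N$ is large. In this scheme the directions along the sphere enter only through error terms, so one may hope that their signature does not matter. However, the $C/t$ estimate of \cite{HPR} comes from a coercive Lyapunov functional, and none is available for \eqref{E:NLS}. We therefore replace the soliton by a self-similar cross-section, for which such an estimate follows from size alone.

Call a pair $(n,p)$ \emph{admissible} if
$$
0<s_c:=\frac n2-\frac{2}{p-1}<1
$$
and, for some $\omega\in\R$, there is a nonzero radial function $Q\in C^2(\R^n)\cap L^{p+1}(\R^n)$ with $\nabla Q\in L^2(\R^n)$ and
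\begin{equation}\label{E:profile}
\Delta Q-i\big(\kappa Q+\tfrac12 y\cdot\nabla Q\big)+|Q|^{p-1}Q=0,\qquad \kappa=\frac1{p-1}+i\omega .
\end{equation}
In that case
\begin{equation}\label{E:U}
U(\tau,x)=\tau^{-\kappa}Q(x/\sqrt\tau),\qquad \tau>0,\quad x\in\R^n,
\end{equation}
solves $i\partial_\tau U+\Delta U+|U|^{p-1}U=0$. The following two theorems are the only non-classical results that we use.
\begin{itemize}
\item[(A)] (Bahri--Martel--Rapha\"el \cite{BMR}.) For each $n\ge1$ there is $\epsilon_n>0$ such that $(n,p)$ is admissible for $1+\frac4n<p<1+\frac4n+\epsilon_n$.
\item[(B)] (Donninger--Sch\"orkhuber \cite{DS}, computer-assisted.) The pair $(3,3)$ is admissible.
\end{itemize}
Both papers produce a nonzero radial finite energy solution of
$$\Delta R-R+ib\big(\tfrac{2}{p-1}R+y\cdot\nabla R\big)+|R|^{p-1}R=0$$
for some $b>0$. Then $Q(y)=(2b)^{-1/(p-1)}\bar R(y/\sqrt{2b})$ solves \eqref{E:profile} with $\omega=-1/(2b)$.

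As in \cite{HPR}, we reverse time, so that the solution lives on $(0,t_0]$ and becomes singular as $t\to0$. The function $\bar\psi(t_0-t)$ then blows up forward in time. We prove the following.

\begin{theorem}\label{T:main}
Let $(n,p)$ be admissible, with $n\le d_+$ and $n<d$. Let $\Gamma\subset\R^d$ be a smooth embedded submanifold of codimension $n$, with smooth maps $e_1,\dots,e_n:\Gamma\to\R^d$ such that
\begin{equation}\label{E:frame}
[e_j(z),e_l(z)]=\delta_{jl},\qquad [e_j(z),v]=0\quad\text{for all }v\in T_z\Gamma .
\end{equation}
Let $K\subset\Gamma$ be compact and nonempty, and let $\sigma\in\mathbb N$. Then there are $t_0>0$ and a solution $\psi\in C((0,t_0],H^\sigma\cap L^\infty(\R^d))$ of \eqref{E:NLS} that blows up at $t=0$ exactly on $K$, in the following way.
\begin{enumerate}
\item[(i)] Near $K$, in the coordinates $X=z+\sum_jx_je_j(z)$ with $z\in\Gamma$, $x\in\R^n$,
\begin{equation}\label{E:form}
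\psi(t,X)=U(\tau,x)\big(1+O((\tau+|x|^2)^{1/4})\big),\qquad \tau=t+\eta(z)^4,
\end{equation}
where $\eta$ is a smooth function on $\Gamma$ whose zero set is $K$.
\item[(ii)] Outside any neighborhood of $K$, $\psi(t)$ converges uniformly to a bounded function as $t\to0$.
\item[(iii)] As $t\to0$,
$$
\|\psi(t)\|_{L^\infty}\sim t^{-1/(p-1)},\qquad \|\nabla\psi(t)\|_{L^2}=t^{-(1-s_c)/2+o(1)} .
$$
\end{enumerate}
If $p$ is an odd integer, $\psi$ can be taken in $C((0,t_0],H^\infty(\R^d))$.
\end{theorem}

The subspace $\Gamma=\{X_1=\dots=X_n=0\}$ satisfies \eqref{E:frame} when $n\le d_+$. Hence (A) and (B) give:

\begin{corollary}\label{C:main}
Let $1\le d_+<d$.
\begin{enumerate}
\item[(a)] If $d_+\ge3$, the cubic non-elliptic NLS has solutions with $H^\infty(\R^d)$ data that blow up in finite time in $H^1$ and in $L^\infty$.
\item[(b)] If $1+\frac4n<p<1+\frac4n+\epsilon_n$ for some $1\le n\le d_+$, the same holds for \eqref{E:NLS} with data in $H^\sigma(\R^d)$, for any given $\sigma$.
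\end{enumerate}
\end{corollary}

\begin{remarks}
1. Part (a) covers $\cD=\partial_1^2+\partial_2^2+\partial_3^2-\partial_4^2$ with $p=3$. Part (b) covers $\cD=\partial_1^2+\partial_2^2-\partial_3^2$ with $3<p<3+\epsilon_2$, and $\cD=\partial_1^2-\partial_2^2$ with $5<p<5+\epsilon_1$. The blow-up set can be a point, a segment or a Cantor set.

2. For the usual NLS, \eqref{E:frame} just says that the normal bundle of $\Gamma$ is trivial. So the blow-up set can be any closed hypersurface if $5<p<5+\epsilon_1$, any smooth knot in $\R^3$ if $3<p<3+\epsilon_2$, and any smooth embedded closed curve in $\R^4$ if $p=3$. The earlier blow-up sets of positive dimension that we know of for the focusing NLS on $\R^d$ are round spheres and circles, obtained by symmetry reduction in the log-log regime \cite{R,RS,HR,Z}. Standing spheres with a self-similar cross-section were predicted for $p>5$ by Baruch--Fibich--Gavish \cite{BFG}. For self-similar blow-up at a point, see \cite{MRS0,Li}.

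3. If $d_+<d$, no closed $\Gamma$ satisfies \eqref{E:frame}: at a maximum of $X_d$ on $\Gamma$, the negative direction $\partial_{X_d}$ would be normal. The singular set must therefore end, and the delay $\eta(z)^4$ in \eqref{E:form} serves this purpose. Delaying an ODE blow-up by a flat function is an idea used by Cazenave--Martel--Zhao \cite{CMZ} for wave equations, and by Cazenave--Han--Martel \cite{CHM} for a Schr\"odinger equation that does not conserve mass. For the heat equation, blow-up profiles were lifted to higher dimensions in \cite{MRS2,CMR}.

4. We do not settle the cubic case with $d_+\le2$, which contains the water wave and optical models. For $d_+=2$ the cross-section is mass-critical, and no finite energy self-similar profile is available. The ranges of $p$ in Corollary \ref{C:main} are inherited from (A) and (B), and any new admissible pair enlarges them. We make no claim of stability.

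5. Global existence for $d=2$, $d_+=1$ and odd $p$ is asserted in \cite{T}. Our two-dimensional examples have powers close to $5$ and not equal to it, so the statements do not overlap. They would conflict if $(1,p)$ were admissible for an odd $p$.
\end{remarks}

The proof occupies three sections. In \S\ref{S:construction} we build, for each $N$, a function $\psi^{(N)}$ without zeros such that
\begin{equation}\label{E:approx}
i\partial_t\psi^{(N)}+\cD\psi^{(N)}+|\psi^{(N)}|^{p-1}\psi^{(N)}=H^{(N)},\qquad H^{(N)}=O(t^N|\psi^{(N)}|).
\end{equation}
We expand $\log\psi^{(N)}$ in terms that are products of a function of $z$ and a homogeneous function of $(\tau,x)$, with logarithms allowed. Each term solves an ODE boundary value problem. The logarithms absorb all solvability conditions, so we need no information on the spectrum of the linearized operator. This gives an error that is flat at the singular set (Prop.~\ref{P:inner}), and a Taylor expansion in $t$ turns it into \eqref{E:approx} (Prop.~\ref{P:approx}). In \S\ref{S:comparison} we solve for $\psi-\psi^{(N)}$ starting from $t=0$ (Prop.~\ref{P:exact}). In \S\ref{S:proof} we deduce Theorem \ref{T:main}.

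\section{Construction of the approximate solution}\label{S:construction}

Throughout, $f(u)=|u|^{p-1}u$ and $\nu=2/(p-1)=2\Re\kappa$, so that $n=2s_c+2\nu$. For $x\in\R^n$ we write $r=|x|$; when $n=1$, radial means even. Let
$$
\Pi=\big([0,\infty)\times\R^n\big)\setminus\{(0,0)\},\qquad \rho=(\tau+r^2)^{1/2}.
$$
A function $w$ on $\Pi$ is \emph{homogeneous of degree $a$} if $w(\lambda^2\tau,\lambda x)=\lambda^aw(\tau,x)$ for all $\lambda>0$. We will use the following identity in any dimension $n'$, where $\xi=\tau/r^2$:
\begin{multline}\label{E:xi}
\Big(\partial_r^2+\frac{n'-1}{r}\partial_r\Big)\big(r^{2\mu}g(\xi)\big)\\
=r^{2\mu-2}\big(4\xi^2g''+(8-8\mu-2n')\xi g'+2\mu(2\mu+n'-2)g\big).
\end{multline}

The leading asymptotics of $Q$ are classical \cite[Chapter 7]{SS}. We need them with all derivatives, so we include a proof.

\begin{lemma}\label{L:profile}
The function $U$ in \eqref{E:U} extends to a smooth function on $\Pi$ that has no zeros.
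\end{lemma}

\begin{proof}
\emph{Step 1: $Q$ has no zeros.} By uniqueness for the radial ODE, $Q(0)\ne0$. Multiply \eqref{E:profile} by $\bar Q$, take the imaginary part and integrate over a ball:
$$
r^{n-1}\Big(\frac r4|Q|^2-\Im(\bar QQ')\Big)=\frac{s_c}{2}\int_0^r|Q(s)|^2s^{n-1}\,ds>0 .
$$
Hence $Q$ never vanishes, and it is smooth by elliptic regularity.

\emph{Step 2: leading behavior at infinity.} The derivative of $|Q|^{(p+3)/2}$ is integrable on $(1,\infty)$, so $Q(r)\to0$. Set
$$
G=i\kappa Q-f(Q),\qquad Z=Q'-\frac{2i}{r}G,\qquad Y=Q+\frac{2i}{r}Z,\qquad W=r^{s_c}Z .
$$
Equation \eqref{E:profile} reads $Q''=-\frac{n-1}{r}Q'+\frac{ir}2Z$. Also $Q'=Z-\frac{2\kappa}rQ+O(|Q|^p/r)$. For $r\ge1$ it follows that
\begin{align*}
Z'&=\Big(\frac{ir}2+\frac{2\kappa-n+1}{r}\Big)Z+O\Big(\frac{|Q|^{p-1}|Z|}{r}+\frac{|Q|}{r^2}\Big),\\
Y'&=Q'-Z+O\Big(\frac{|Z|}{r^2}+\frac{|Q|}{r^3}\Big).
\end{align*}
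With $\varepsilon(r)=|Q|^{p-1}+r^{s_c-1}$, which tends to $0$, this gives
\begin{equation}\label{E:YW}
\begin{aligned}
rY'&=-2\kappa Y+O\big(\varepsilon(|Y|+|W|)\big),\\
rW'&=\big(\tfrac i2r^2+2\kappa-n+1+s_c\big)W+O\big(\varepsilon(|Y|+|W|)\big).
\end{aligned}
\end{equation}
The two coefficients have real parts $-\nu$ and $-\nu+1-s_c$. Moreover $(Y,W)\neq0$, since $Q\ne0$. So $|W|/|Y|$ is strictly increasing at every large $r$ where it equals $1$. Hence either $|W|>|Y|$ for all large $r$, or $|W|<|Y|$ for all large $r$.

In the first case, \eqref{E:YW} gives $|Z|=r^{-\nu+1-2s_c+o(1)}$, and $|Q'-Z|\lesssim r^{s_c-1}|Z|$. Then $|Q'|^2r^{n-1}=r^{1-2s_c+o(1)}$, which is not integrable because $s_c<1$. This contradicts $\nabla Q\in L^2$.

So the second case holds, and $|Q|\sim|Y|=r^{-\nu+o(1)}$. Now $\varepsilon$ is bounded by a negative power of $r$. The first equation in \eqref{E:YW} then shows that $r^{2\kappa}Y$ has a nonzero limit, and $r^{2\kappa}Q$ has the same limit. In addition $|Z|\lesssim r^{-\nu-s_c}$.

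\emph{Step 3: smoothness.} Write $Q(r)=r^{-2\kappa}g(r^{-2})$, so that $U=r^{-2\kappa}g(\tau/r^2)$. By Step 2, $g$ has a nonzero limit at $\xi=0$, and
\begin{equation}\label{E:gprime}
g'(\xi)=O(\xi^{-(3-s_c)/2})=o(\xi^{-(2-s_c)}).
\end{equation}
It remains to show that all derivatives of $g$ are bounded on $(0,1]$. Let $\gamma_j=8+8\kappa-2n+8j$, so that $\Re\gamma_j/4=2-s_c+2j>1$. Using \eqref{E:xi} and differentiating $j$ times, we find that $v_j=g^{(j+1)}$ satisfies
\begin{equation}\label{E:vj}
4\xi^2v_j'+(i+\gamma_j\xi)v_j=F_j ,
\end{equation}
where $F_j$ is a smooth function of $g\ne0$ and of $g',\dots,g^{(j)}$.

Assume that $g,\dots,g^{(j)}$ are bounded, so that $F_j=O(1)$. We have $v_j=o(\xi^{-\Re\gamma_j/4})$. For $j=0$ this is \eqref{E:gprime}, and for $j\ge1$ the equation for $v_{j-1}$ gives $v_j=O(\xi^{-2})$. Integrating \eqref{E:vj} from $0$ with the factor $\xi^{\gamma_j/4}e^{-i/(4\xi)}$, we obtain
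\begin{equation}\label{E:vjint}
|v_j(\xi)|\le\xi^{-\Re\gamma_j/4}\int_0^\xi s^{\Re\gamma_j/4-2}|F_j(s)|\,ds\lesssim\xi^{-1}.
\end{equation}
Hence $F_j'=O(\xi^{-1})$. Now $v_j+iF_j$ solves \eqref{E:vj} with right side $4i\xi^2F_j'+i\gamma_j\xi F_j=O(\xi)$. The first inequality in \eqref{E:vjint}, applied to this function, shows that $v_j$ is bounded. This closes the induction.
\end{proof}

For $a\in\mathbb Z$, let $\cH^a$ be the span of the functions
$$
P(x)\,w(\tau,x)\,(\log\rho)^k,\qquad k=0,1,2,\dots,
$$
where $P$ is a real homogeneous polynomial, and $w\in C^\infty(\Pi)$ is radial in $x$ and homogeneous of degree $a-\deg P$. We have $\cH^a\cH^{a'}\subset\cH^{a+a'}$, and $\partial_\tau$, $\partial_{x_j}$ lower $a$ by $2$ and $1$.

By Lemma \ref{L:profile}, $\rho^{2\kappa}U$ has a smooth radial logarithm that is homogeneous of degree $0$. So $U=e^{\Phi_0}$ with $\Phi_0\in\cH^0$, and the first derivatives of $\Phi_0$ are homogeneous. The function $V=|U|^{p-1}$ is homogeneous of degree $-2$, and
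\begin{equation}\label{E:Phi0}
i\partial_\tau\Phi_0+\Delta\Phi_0+\nabla\Phi_0\cdot\nabla\Phi_0+e^{(p-1)\Re\Phi_0}=0 .
\end{equation}
The linearization of \eqref{E:Phi0} is the real-linear operator
$$
\cL\varphi=i\partial_\tau\varphi+\Delta\varphi+2\nabla\Phi_0\cdot\nabla\varphi+(p-1)V\Re\varphi .
$$

\begin{lemma}\label{L:onto}
For every $a\in\mathbb Z$, $\cL$ maps $\cH^a$ onto $\cH^{a-2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a radial system.} Every homogeneous polynomial is a sum of harmonic ones multiplied by powers of $r^2$. So we fix a real harmonic homogeneous polynomial $P\neq0$ of degree $\ell$, and put $n'=n+2\ell$. For radial $w$ we have $\cL(Pw)=P\cL_\ell w$. The pair $(\cL_\ell w,\overline{\cL_\ell w})$ is the value at $(w,\bar w)$ of the complex-linear operator
$$
\vec\cL=i\sigma_3\partial_\tau+\partial_r^2+\frac{n'-1}{r}\partial_r+B_1\,r\partial_r+B_0,\qquad \sigma_3=\operatorname{diag}(1,-1),
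$$
where
$$
B_1=\frac2r\operatorname{diag}(\partial_r\Phi_0,\partial_r\bar\Phi_0),\qquad
B_0=\ell B_1+\frac{p-1}{2}V\begin{pmatrix}1&1\\1&1\end{pmatrix}.
$$
These matrices are smooth on $\Pi$, radial, and homogeneous of degree $-2$. Conversely, if $\vec\cL(w_1,w_2)=(F_1,\bar F_1)$, then $\cL_\ell\big(\frac12(w_1+\bar w_2)\big)=F_1$.

Let $\vec F\in C^\infty(\Pi;\C^2)$ be radial and homogeneous of degree $-2$. We will find radial solutions of
\begin{equation}\label{E:family}
\vec\cL\,\vec w_\mu=\rho^{2\mu}\vec F
\end{equation}
that are homogeneous of degree $2\mu$ and meromorphic in $\mu\in\C$, with values in $C^\infty(\Pi)$. This proves the lemma. Indeed, let $2\mu_0=a-\ell$ and
$$
\vec w=\frac{k!}{2^k}\operatorname{Res}_{\mu=\mu_0}\frac{\vec w_\mu}{(\mu-\mu_0)^{k+1}} .
$$
Then $\vec\cL\vec w=(\log\rho)^k\rho^{2\mu_0}\vec F$. Since $\rho^{-2\mu}\vec w_\mu$ has degree $0$, $\vec w$ is a polynomial in $\log\rho$ whose coefficients are homogeneous of degree $2\mu_0$.

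\emph{Step 2: the region $r\ge\sqrt\tau$.} Write $\vec w_\mu=r^{2\mu}g(\xi)$ with $0\le\xi\le1$. By \eqref{E:xi}, equation \eqref{E:family} becomes
\begin{equation}\label{E:outer}
4\xi^2g''+(i\sigma_3+\xi A_1)g'+A_0g=F,
\end{equation}
where $A_0,A_1,F$ are smooth in $\xi\in[0,1]$ and entire in $\mu$. We claim that for each $c\in\C^2$ there is a solution $g\in C^\infty[0,1]$ with $g(0)=c$, affine in $c$ and entire in $\mu$.

Since $i\sigma_3$ is invertible, \eqref{E:outer} determines the Taylor coefficients of $g$ recursively from $c$, as entire functions of $\mu$. Let $g_J$ be the resulting polynomial of degree $J$. It solves \eqref{E:outer} up to $\xi^J$ times a smooth function. For $\vec e=\big(g-g_J,\ \xi(g-g_J)'\big)$, the equation takes the form
\begin{equation}\label{E:system}
\vec e\,'=\frac{i\Lambda}{\xi^2}\vec e+\frac{A}{\xi}\vec e+\xi^{J-1}R_J,\qquad \Lambda=\operatorname{diag}(0,0,-\tfrac14,\tfrac14).
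\end{equation}
Here $A$ and $R_J$ are smooth in $\xi$ and entire in $\mu$, and $A$ is independent of $J$. The first term generates a unitary flow. Therefore, for $\mu$ in a bounded set and $J>2\sup|A|$, the map
$$
\vec e\mapsto\int_0^\xi e^{i\Lambda(1/s-1/\xi)}\Big(\frac As\vec e+s^{J-1}R_J\Big)ds
$$
is a contraction for the norm $\sup\xi^{-J}|\vec e|$. Its fixed point is holomorphic in $\mu$, and it is the only solution of \eqref{E:system} that is $O(\xi^J)$. By this uniqueness, $g$ does not depend on $J$. Differentiating \eqref{E:system} gives $\partial_\xi^k\vec e=O(\xi^{J-2k})$, locally uniformly in $\mu$. As $J$ is arbitrary, the claim follows.

\emph{Step 3: matching.} In the region $r\le\sqrt\tau$, write $\vec w_\mu=\tau^\mu\tilde g(r/\sqrt\tau)$. Then \eqref{E:family} is a radial elliptic system in the unit ball of $\R^{n'}$, with the Laplacian as principal part and smooth coefficients. By the usual Volterra iteration, for each $\tilde c\in\C^2$ it has a smooth even solution with $\tilde g(0)=\tilde c$, affine in $\tilde c$ and entire in $\mu$.

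Matching values and first derivatives at $r=\sqrt\tau$ gives a $4\times4$ linear system for $(c,\tilde c)$, with entire coefficients. By Cramer's rule, it suffices to show that its determinant is not identically zero.

Suppose that the determinant vanishes at a real $\mu$. Then $\vec\cL$ annihilates a nonzero smooth pair $(w_1,w_2)$ that is homogeneous of degree $2\mu$. At least one of $w_1+\bar w_2$ and $i(w_1-\bar w_2)$ is a nonzero solution $w$ of $\cL_\ell w=0$. The function $u=UPw$ solves
$$
i\partial_\tau u+\Delta u+Vu+(p-1)VU\Re(u/U)=0 .
$$
If $\mu$ is sufficiently negative, then $u(\tau)\in H^2(\R^n)$, and $\|u(\tau)\|_{L^2}$ is a positive multiple of $\tau^{\mu+(\ell+s_c)/2}$. On the other hand, the equation gives
$$
\Big|\frac{d}{d\tau}\|u\|_{L^2}\Big|\le(p-1)\|V(\tau)\|_{L^\infty}\|u\|_{L^2}\le\frac C\tau\|u\|_{L^2},
$$
with $C$ independent of $\mu$. This is impossible for large negative $\mu$.
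\end{proof}

We now place the profile along $\Gamma$. We look for $\psi$ in the form $e^\Phi$, for which the left side of \eqref{E:NLS} equals $e^\Phi\cE(\Phi)$ with
$$
\cE(\Phi)=i\partial_t\Phi+\cD\Phi+[\nabla\Phi,\nabla\Phi]+e^{(p-1)\Re\Phi}.
$$

By \eqref{E:frame}, the vectors $e_j(z)$ span a complement of $T_z\Gamma$. Choose an open set $\Gamma_0\Subset\Gamma$ containing $K$, and a small $r_0>0$. Then $(x,z)\mapsto z+\sum_jx_je_j(z)$ is a diffeomorphism from $\{|x|<r_0\}\times\Gamma_0$ onto an open set $\Omega\subset\R^d$, and it remains one on a slightly larger set. Below, $\partial_z$ stands for any smooth vector field on $\Gamma$, and $\partial$ for either $\partial_z$ or $\partial_{x_j}$. At $x=0$, the form $[\cdot,\cdot]$ is the direct sum of $|dx|^2$ and a form on $T\Gamma$. Hence
\begin{equation}\label{E:R}
\cD=\Delta_x+\cR ,
\end{equation}
where $\cR$ is a finite sum of operators of the types $x_j\partial\partial$, $\partial_z\partial_z$ and $\partial$, with coefficients smooth in $(x,z)$. The signature of $\cD$ along $\Gamma$ appears only in $\cR$.

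Fix a real $\eta\in C^\infty(\Gamma)$ that has zero set $K$ and vanishes to infinite order there. From now on, functions of $(\tau,x)$ are evaluated at $\tau=t+\eta(z)^4$. Thus
\begin{equation}\label{E:rho}
\rho^2=t+\eta(z)^4+|x|^2,\qquad \sqrt t\le\rho,\qquad|\eta|\le\rho^{1/2}.
\end{equation}
On $[0,1]\times\Omega$, the function $\rho$ is bounded and vanishes exactly on $\Sigma=\{0\}\times K$. For $a\in\frac12\mathbb Z$, we introduce three classes of smooth functions on $([0,1]\times\Omega)\setminus\Sigma$.

\smallskip
$\bullet$ $S^a$ consists of the functions $u$ such that, for all $j,\beta,l$ and $\epsilon>0$,
$$
|\partial_t^j\partial_x^\beta\partial_z^lu|\lesssim\rho^{a-2j-|\beta|-l/2-\epsilon}.
$$

$\bullet$ $\cA^a$ consists of the finite sums of terms $c(z)\eta(z)^kW(\tau,x)$, where $c\in C^\infty(\Gamma)$ is real, $k\ge0$ is an integer, $W\in\cH^{a'}$, and $a'+k/2\ge a$.

$\bullet$ $\cB^a$ consists of the functions $u$ for which there are $u_j\in\cA^{a+j}$, $j\ge0$, with $u-\sum_{j<J}u_j\in S^{a+J}$ for every $J\ge0$.

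\smallskip
\noindent These classes decrease with $a$ and are stable under conjugation. Orders add under multiplication. We also have the following properties.

(P1) In each class, $\partial_t$, $\partial_{x_j}$ and $\partial_z$ lower the order by at most $2$, $1$ and $\frac12$. For $\cA^a$ and $\partial_z$, this follows from
$$
\partial_z(\eta^kW)=(\partial_z\eta)\big(k\eta^{k-1}W+4\eta^{k+3}\partial_\tau W\big).
$$
Together with \eqref{E:rho}, it shows that $\cA^a\subset\cB^a\subset S^a$.

(P2) By Taylor's formula in $x$, smooth functions of $(x,z)$ belong to $\cB^0$. Since $x_j\in\cA^1$, the operator $\cR$ maps $\cB^a$ to $\cB^{a-1}$. Applying \eqref{E:R} to a product, we get
$$
[\nabla u,\nabla u']-\nabla_xu\cdot\nabla_xu'\in\cB^{a+a'-1}\qquad\text{for }u\in\cB^a,\ u'\in\cB^{a'}.
$$

(P3) If $u\in\cB^a$ with $a\ge1$, Taylor's formula gives $e^u-1-u\in\cB^{2a}$.

(P4) The operator $\cL$, with $\partial_\tau$ read as $\partial_t$, commutes with multiplication by real functions of $z$. By Lemma \ref{L:onto}, it maps $\cA^a$ onto $\cA^{a-2}$.

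\begin{proposition}\label{P:inner}
There is $\varphi\in S^1$ such that $\cE(\Phi_0+\varphi)\in S^a$ for every $a$.
\end{proposition}

\begin{proof}
We first construct $\Phi_j\in\cA^j$, $j\ge1$, such that
\begin{equation}\label{E:induction}
\cE(\Phi_0+\dots+\Phi_J)\in\cB^{J-1}\qquad\text{for all }J\ge0 .
\end{equation}
For $J=0$ this follows from \eqref{E:Phi0} and (P2).

Let $J\ge1$, and assume \eqref{E:induction} for $J-1$. Put $u=\Phi_1+\dots+\Phi_{J-1}\in\cA^1$. For $v\in\cA^J$, the difference $\cE(\Phi_0+u+v)-\cE(\Phi_0+u)-\cL v$ is the sum of the four terms
\begin{gather*}
\cR v,\qquad 2\big([\nabla\Phi_0,\nabla v]-\nabla_x\Phi_0\cdot\nabla_xv\big),\qquad[\nabla(2u+v),\nabla v],\\
V\Big(e^{(p-1)\Re u}\big(e^{(p-1)\Re v}-1\big)-(p-1)\Re v\Big).
\end{gather*}
By (P1)--(P3), each of them lies in $\cB^{J-1}$. By hypothesis, $\cE(\Phi_0+u)$ equals some $F\in\cA^{J-2}$ modulo $\cB^{J-1}$. Using (P4), choose $\Phi_J\in\cA^J$ with $\cL\Phi_J=-F$. This gives \eqref{E:induction} for $J$.

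We sum the series by Borel's method. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. The functions $\chi(\rho/\delta)$, $0<\delta\le1$, are bounded in $S^0$ and supported in $\rho\lesssim\delta$. Hence $\chi(\rho/\delta)\Phi_j\to0$ in every seminorm of $S^{j-1}$ as $\delta\to0$. If $\delta_j\to0$ fast enough, then
$$
\varphi=\sum_{j\ge1}\chi(\rho/\delta_j)\Phi_j
$$
satisfies $\varphi-\sum_{j=1}^J\Phi_j\in S^{J+1}$ for all $J\ge0$. Consequently, $\cE(\Phi_0+\varphi)$ differs from the function in \eqref{E:induction} by an element of $S^{J-1}$. So it belongs to $S^{J-1}$ for every $J$.
\end{proof}

The error is now small in terms of $\rho$, whereas \S\ref{S:comparison} needs it to be small in terms of $t$. We must also leave $\Omega$. Fix an integer $m\ge d$ with $m(p-1)\ge2$. Fix $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$ and $\zeta=1$ near $K$, and set
\begin{equation}\label{E:Phi}
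\Phi=\zeta\,(\Phi_0+\varphi)-(1-\zeta)\,m\log\la X\ra,\qquad\tilde\rho=\zeta\rho+1-\zeta .
\end{equation}
Since the first derivatives of $\Phi_0$ are homogeneous and $\varphi\in S^1$,
\begin{equation}\label{E:Phibounds}
|e^\Phi|\sim\tilde\rho^{-\nu}\la X\ra^{-m},\qquad|\partial_X^\alpha\Phi|\lesssim\tilde\rho^{-|\alpha|}\quad(|\alpha|\ge1),\qquad\sqrt t\le\tilde\rho\lesssim1 .
\end{equation}

\begin{proposition}\label{P:approx}
There are smooth functions $\phi_k(X)$, $k\ge1$, bounded on $\R^d$ with all their derivatives, with the following property. For each $N\ge1$, the function
$$
\psi^{(N)}=\exp\Big(\Phi+\sum_{k=1}^Nt^k\phi_k\Big)
$$
satisfies \eqref{E:approx}, and for all $\alpha$ and $0<t\le1$,
\begin{equation}\label{E:H}
|\partial_X^\alpha H^{(N)}|\le C_{N,\alpha}\,t^{N-\frac1{p-1}-\frac{|\alpha|}2}\la X\ra^{-m-2N}.
\end{equation}
Moreover, given $\sigma$, there is $t_1(N,\sigma)>0$ such that for $0<t\le t_1$ and $|\alpha|\le\sigma$,
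\begin{equation}\label{E:psiN}
\la X\ra^{-m}\lesssim|\psi^{(N)}|\lesssim t^{-\frac1{p-1}}\la X\ra^{-m},\qquad
|\partial_X^\alpha\psi^{(N)}|\lesssim_\alpha t^{-|\alpha|/2}|\psi^{(N)}| .
\end{equation}
The implicit constants in \eqref{E:psiN} do not depend on $N$ or $\sigma$.
\end{proposition}

\begin{proof}
Let $\cF^a$ be the set of $u\in C^\infty([0,1]\times\R^d)$ such that
$$
|\partial_t^j\partial_X^\alpha u|\lesssim\tilde\rho^{\,L}\la X\ra^{-a-2j-|\alpha|}\qquad\text{for all }j,\alpha,L .
$$
A smooth function off $\Sigma$ that obeys these bounds extends smoothly by zero to $\Sigma$. Proposition \ref{P:inner} and the condition $m(p-1)\ge2$ give $\cE(\Phi)\in\cF^2$.

Consider the functions $\nabla\Phi$ and $e^{(p-1)\Re\Phi}$. Near $\Sigma$, each of their derivatives is bounded by a negative power of $\tilde\rho$. For large $|X|$, they are time-independent symbols of orders $-1$ and $-2$. Therefore, for any $\phi\in\cF^0$,
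\begin{multline}\label{E:Ephi}
\cE(\Phi+\phi)=\cE(\Phi)+i\partial_t\phi+\cD\phi+[\nabla(2\Phi+\phi),\nabla\phi]\\
+e^{(p-1)\Re\Phi}\big(e^{(p-1)\Re\phi}-1\big)\in\cF^2 .
\end{multline}

We choose time-independent functions $\phi_k\in\cF^{2k}$ inductively, so that
$$
\cE_N:=\cE\Big(\Phi+\sum_{k=1}^Nt^k\phi_k\Big)\quad\text{satisfies}\quad\partial_t^j\cE_N|_{t=0}=0\ \text{ for }j<N .
$$
Note that $t^k\phi_k\in\cF^0$, so $\cE_N\in\cF^2$ by \eqref{E:Ephi}. For $N=0$ there is nothing to check. Given $\cE_N$, put
$$
\phi_{N+1}=\frac{i}{(N+1)!}\,\partial_t^N\cE_N\big|_{t=0}.
$$
This belongs to $\cF^{2N+2}$, because $\tilde\rho$ is nondecreasing in $t$. At a fixed $X\notin K$, \eqref{E:Ephi} shows that
$$
\cE_{N+1}=\cE_N+i(N+1)t^N\phi_{N+1}+O(t^{N+1})=O(t^{N+1}).
$$
On $K$, all derivatives of $\cE_{N+1}$ vanish at $t=0$. This completes the induction.

Taylor's formula in $t$ now gives $|\partial_X^\alpha\cE_N|\le C_{N,\alpha}t^N\la X\ra^{-2N}$. Since $H^{(N)}=\psi^{(N)}\cE_N$, \eqref{E:H} follows from \eqref{E:Phibounds}. Finally, choose $t_1\le1$ so that $|\partial_X^\alpha\sum_{k\le N}t^k\phi_k|\le1$ for $t\le t_1$ and $|\alpha|\le\sigma$. Then \eqref{E:psiN} follows from \eqref{E:Phibounds}, since $\Phi$ does not depend on $N$.
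\end{proof}

\section{Comparison to an exact solution}\label{S:comparison}

Fix an integer $\sigma\ge2(m+d)$. We measure the remainder $h=\psi-\psi^{(N)}$ in the norms
\begin{equation}\label{E:norm}
\|h\|_{\sigma,t}=\sum_{|\alpha|\le\sigma}t^{|\alpha|/2}\|\la X\ra^{m_\alpha}\partial^\alpha h\|_{L^2(\R^d)},\qquad m_\alpha=\min(m,\sigma-|\alpha|),
\end{equation}
where now $\partial=\partial_X$. The powers of $t$ play the same role as in the scaled norms of \cite{HPR}. The spatial weights follow an idea of Cazenave--Naumkin \cite{CN}: they keep the solution away from zero, where $f$ need not be smooth. In this section, implicit constants may depend on $\sigma$ but not on $N$.

Sobolev's inequality at scale $\sqrt t$, together with \eqref{E:psiN}, gives for $t\le t_1$
\begin{equation}\label{E:sob}
t^{|\alpha|/2}|\partial^\alpha h|\lesssim t^{-d/4}\|h\|_{\sigma,t}\la X\ra^{-m}\lesssim t^{-d/4}\|h\|_{\sigma,t}|\psi^{(N)}|,\qquad|\alpha|\le\sigma/2 .
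\end{equation}
Here we used that $m_{\alpha+\beta}=m$ when $|\alpha|\le\sigma/2$ and $|\beta|\le d$. After decreasing $t_1$, it follows that
\begin{equation}\label{E:half}
\|h\|_{\sigma,t}\le t^d\quad\Longrightarrow\quad|h|\le\tfrac12|\psi^{(N)}| .
\end{equation}

\begin{lemma}\label{L:estimates}
For $0<s\le t\le1$,
\begin{equation}\label{E:linear}
\|e^{i(t-s)\cD}h\|_{\sigma,t}\lesssim(t/s)^{\sigma/2}\|h\|_{\sigma,s}.
\end{equation}
If $t\le t_1$ and $\|h_1\|_{\sigma,t},\|h_2\|_{\sigma,t}\le t^d$, then
\begin{equation}\label{E:lip}
\|f(\psi^{(N)}+h_1)-f(\psi^{(N)}+h_2)\|_{\sigma,t}\lesssim t^{-1}\|h_1-h_2\|_{\sigma,t}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta=t-s$. The group $e^{i\theta\cD}$ is unitary on $L^2$ for every signature. It commutes with derivatives, and $X_je^{i\theta\cD}=e^{i\theta\cD}(X_j\mp2i\theta\partial_j)$. Hence
$$
\|\la X\ra^{m_\alpha}\partial^\alpha e^{i\theta\cD}h\|_{L^2}\lesssim\sum_{|\beta|\le m_\alpha}\theta^{|\beta|}\|\la X\ra^{m_\alpha-|\beta|}\partial^{\alpha+\beta}h\|_{L^2}.
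$$
In this sum, $|\alpha+\beta|\le\sigma$, $m_\alpha-|\beta|\le m_{\alpha+\beta}$ and $\theta^{|\beta|}\le t^{|\beta|/2}$. So $\|e^{i\theta\cD}h\|_{\sigma,t}\lesssim\|h\|_{\sigma,t}$, and \eqref{E:linear} follows.

For \eqref{E:lip}, put $v=h_1-h_2$. The difference to be estimated is an average of $Df(u)v$, where $u=\psi^{(N)}+h$ and $h$ runs over the segment from $h_2$ to $h_1$. By \eqref{E:half}, $|u|\sim|\psi^{(N)}|$, so $|D^{k+1}f(u)|\lesssim|\psi^{(N)}|^{p-1-k}$ for $k\le\sigma$. Write $\tilde\partial=t^{1/2}\partial$. By the chain rule and \eqref{E:psiN}, $|\tilde\partial^\alpha(Df(u)v)|$ is bounded by a sum of terms
$$
\frac Ct\,|\tilde\partial^\beta v|\prod_{j=1}^k\frac{|\tilde\partial^{\alpha_j}u|}{|\psi^{(N)}|},\qquad\alpha_1+\dots+\alpha_k+\beta=\alpha .
$$
By \eqref{E:psiN} and \eqref{E:sob}, each quotient with $|\alpha_j|\le\sigma/2$ is bounded. If this holds for all $j$, the term is $\lesssim t^{-1}|\tilde\partial^\beta v|$. Otherwise exactly one index, say $\alpha_1$, has length greater than $\sigma/2$, and then $|\beta|\le\sigma/2$. Applying \eqref{E:sob} to $v$, we bound the term by a constant times
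$$
t^{-1}\big(|\tilde\partial^\beta v|+t^{-d/4}\|v\|_{\sigma,t}\,|\tilde\partial^{\alpha_1}h|\big).
$$
Multiply by $\la X\ra^{m_\alpha}$ and take the $L^2$ norm. Since $m_\alpha\le\min(m_\beta,m_{\alpha_1})$ and $\|h\|_{\sigma,t}\le t^d$, we obtain \eqref{E:lip}.
\end{proof}

\begin{proposition}\label{P:exact}
For every sufficiently large $N$, there are $t_0>0$ and a solution $\psi=\psi^{(N)}+h\in C((0,t_0],H^\sigma)$ of \eqref{E:NLS} with
\begin{equation}\label{E:hbound}
\|h(t)\|_{\sigma,t}\le t^{N/2},\qquad0<t\le t_0 .
\end{equation}
\end{proposition}

\begin{proof}
Take $N\ge\max(2d,\,2\sigma,\,2/(p-1))$ and $t_0\le t_1$. By \eqref{E:H},
$$
\|H^{(N)}(t)\|_{\sigma,t}\le C_Nt^{N/2}.
$$
We look for a fixed point of
$$
\mathcal Th(t)=i\int_0^te^{i(t-s)\cD}\Big(f(\psi^{(N)}+h)-f(\psi^{(N)})+H^{(N)}\Big)(s)\,ds .
$$
We work with continuous maps from $(0,t_0]$ to the space normed by $\|\cdot\|_{\sigma,1}$, in the closed unit ball of
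$$
\|h\|_*=\sup_{0<t\le t_0}t^{-N/2}\|h(t)\|_{\sigma,t}.
$$
Lemma \ref{L:estimates} applies on this ball. Since
$$
\int_0^t(t/s)^{\sigma/2}s^{N/2-1}\,ds=\frac{2}{N-\sigma}\,t^{N/2},
$$
it gives
$$
\|\mathcal Th_1-\mathcal Th_2\|_*\le\frac{C}{N-\sigma}\|h_1-h_2\|_*,\qquad\|\mathcal T0\|_*\le C_N'\,t_0 ,
$$
where $C$ does not depend on $N$. First take $N$ so large that $C/(N-\sigma)\le\frac12$, and then $t_0$ so small that $C_N't_0\le\frac12$. Then $\mathcal T$ is a contraction of the ball into itself. If $h$ is its fixed point, $\psi^{(N)}+h$ solves \eqref{E:NLS} by \eqref{E:approx}. Finally, $\psi^{(N)}\in C((0,t_0],H^\sigma)$ because $m\ge d$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

We may increase $\sigma$ so that $\sigma\ge2(m+d)$. Let $\psi=\psi^{(N)}+h$ be given by Proposition \ref{P:exact}. By \eqref{E:sob} and \eqref{E:hbound},
\begin{equation}\label{E:final}
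\psi=\psi^{(N)}(1+O(t)),\qquad\|h(t)\|_{L^\infty}+\|\nabla h(t)\|_{L^2}\to0\quad\text{as }t\to0 .
\end{equation}
Where $\zeta=1$, we have $\psi^{(N)}=Ue^{\varphi+O(t)}$ with $\varphi=O(\rho^{1/2})$. This proves (i). Outside a neighborhood of $K$, the functions $\psi^{(N)}$ and $\partial_t\psi^{(N)}$ are bounded up to $t=0$, which proves (ii). At each point of $K$, (i) gives $t^{1/(p-1)}|\psi|\to|Q(0)|\neq0$. Together with \eqref{E:psiN}, this proves the first statement in (iii).

We turn to the gradient. By \eqref{E:Phibounds}, $|\nabla\psi^{(N)}|\lesssim(t+|x|^2)^{-(\nu+1)/2}$ in $\Omega$, and $|\nabla\psi^{(N)}|\lesssim\la X\ra^{-m}$ elsewhere. Since $2\nu+2>n$, it follows that $\|\nabla\psi\|_{L^2}^2\lesssim t^{s_c-1}$.

For the lower bound, fix $z_0\in K$ and $\epsilon>0$. As $\eta$ is flat at $z_0$, for small $t$ we have $t\le\tau\le2t$ at all $z\in\Gamma$ within distance $t^\epsilon$ of $z_0$. For such $z$ and for $|x|\le\sqrt\tau$,
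$$
\nabla_x\psi^{(N)}=\nabla_xU+O(\tau^{-\nu/2-1/4}),\qquad\int_{|x|\le\sqrt\tau}|\nabla_xU|^2\,dx=c\,\tau^{s_c-1}.
$$
Here $c>0$, because no nonzero constant solves \eqref{E:profile} in a ball. The square of the error term has integral $O(\tau^{s_c-1/2})$, which is negligible. Integrating in $z$ and using \eqref{E:final}, we get $\|\nabla\psi\|_{L^2}^2\gtrsim t^{s_c-1+\epsilon(d-n)}$ for small $\epsilon$. This completes (iii).

It remains to treat the regularity when $p$ is an odd integer. By \eqref{E:psiN} and \eqref{E:half}, every solution given by Proposition \ref{P:exact} satisfies $\|\psi(t)\|_{L^\infty}^{p-1}\le C_0/t$, with $C_0$ independent of $N$ and $\sigma$. Choose $N>2pC_0$ in the construction of $\psi$. Given $\sigma'>\sigma$, let $\psi'$ be the solution obtained from $\sigma'$ and a large $N'\ge N$. For small $t$,
$$
\|\psi-\psi'\|_{L^2}\lesssim t^{N/2},\qquad\frac{d}{dt}\|\psi-\psi'\|_{L^2}\le\frac{pC_0}{t}\|\psi-\psi'\|_{L^2}.
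$$
Thus $t^{-pC_0}\|\psi-\psi'\|_{L^2}$ is nonincreasing and tends to $0$ as $t\to0$, so it vanishes. Hence $\psi(t)\in H^{\sigma'}$ for small $t$. Since $f$ is a polynomial, we have $\|f(\psi)\|_{H^{\sigma'}}\lesssim\|\psi\|_{L^\infty}^{p-1}\|\psi\|_{H^{\sigma'}}$, and this regularity persists on all of $(0,t_0]$. As $\sigma'$ is arbitrary, $\psi\in C((0,t_0],H^\infty)$. \qed

\end{document}
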